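\documentclass[abstract=true,DIV=14,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\poly}{\operatorname{poly}}

\title{Distances and diameters of polytopes:\\ almost linear hardness of approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The simplex method walks along the edges of a polytope, so the best it can do is governed by distances in the graph of the polytope and by their maximum, the \emph{diameter}. Both are NP-hard to compute, but their approximability has remained open. The best lower bounds known to us are a constant slightly above $1$ for the diameter (Wulf) and, under the Exponential Time Hypothesis, $\Omega(\log m/\log\log m)$ for distances (Cardinal and Steiner), where $m$ is the number of inequalities.

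We show that both quantities are NP-hard to approximate within $m^{1-\varepsilon}$, for every $\varepsilon>0$. This holds for simple polytopes, and also for network flow polytopes with small capacities, where a linear factor is trivial. For the diameter of simple polytopes, this approximation task is even $\Pi_2^P$-hard. On bipartite perfect matching polytopes, it is NP-hard to tell distance $2$ from distance $m^{1-\varepsilon}$, and to approximate the diameter or the circuit diameter within any constant.
\end{abstract}

\section{Introduction}

The vertices and edges of a polytope form a connected graph. The \emph{distance} between two vertices is measured in this graph, and the \emph{diameter} is the largest distance. A path is \emph{monotone} for a linear objective if each step strictly improves it. A shortest monotone path to the optimum is what an ideal pivot rule for the simplex method would follow. Of particular interest are \emph{simple} polytopes, which correspond to nondegenerate linear programs: the number of facets through each vertex equals the dimension. Throughout, a polytope is given by $m$ rational linear inequalities.

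Frieze and Teng~\cite{FT} proved in 1994 that computing the diameter is weakly NP-hard. Sanit\`a~\cite{San} proved strong NP-hardness, and showed that finding a farthest pair of vertices is APX-hard. N\"obel and Steiner~\cite{NS} obtained NP-hardness for perfect matching polytopes of bipartite graphs. For the same class, Wulf~\cite{Wulf} showed that the exact problem is $\Pi_2^P$-hard, and that a $(1+\varepsilon_0)$-approximation is NP-hard for some small $\varepsilon_0>0$. These results leave open whether the diameter of every polytope can be efficiently approximated within a factor of, say, two.

Distances are NP-hard to compute on bipartite perfect matching polytopes~\cite{Aich,Ito}, and so are monotone distances~\cite{DKS}. Cardinal and Steiner~\cite{CS} showed that on these polytopes no efficient algorithm finds paths within a constant factor of the shortest, unless P${}={}$NP. Under the Exponential Time Hypothesis they obtained a factor of $\Omega(\log m/\log\log m)$. For simple polytopes, Black and Steiner~\cite{BS} recently proved NP-hardness of computing shortest monotone paths and diameters exactly.

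Our starting point is an idea that Hu and Kozma~\cite{HK} use for an unrelated problem, that of finding short relaxation sequences for the Bellman-Ford algorithm. In their reduction, an instance of the two-disjoint-paths problem acts as a \emph{gate}. Its own cost is negligible, but it decides how a single path can pass through the expensive parts of the graph. Composing many copies of the gate makes the gap almost linear. The idea suits polytopes because one edge of a polytope can do a great deal of work at once. We build polytopes in which a gate decides whether such edges exist.

\paragraph{Our results.}
Fix any $\varepsilon>0$. In \S\,\ref{sec:dist} we show that distances and monotone distances are NP-hard to approximate within $m^{1-\varepsilon}$, both on bipartite perfect matching polytopes and on simple polytopes. Thus, unless P${}={}$NP, no efficient pivot rule comes within this factor of the ideal one, even without degeneracy.

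Our main results concern the diameter. Approximating it within $m^{1-\varepsilon}$ is $\Pi_2^P$-hard for simple polytopes (\S\,\ref{sec:diamsimple}). It is NP-hard for network flow polytopes with all capacities equal to $2$ (\S\,\ref{sec:flow}), whose constraint matrices are totally unimodular. Finally, for bipartite perfect matching polytopes we rule out every constant factor, and also $2^{\log^{1-\varepsilon}m}$ unless NP has quasi-polynomial-time algorithms (\S\,\ref{sec:diampm}).

The exponent $1-\varepsilon$ is optimal for our matching and flow polytopes, since a polytope with vertices in $\{0,1,2\}^d$ has diameter at most $2d$~\cite{KO}. In general, a superlinear gap would require polytopes of superlinear diameter.

\paragraph{Further related work.}
Copies of a two-disjoint-paths instance were used before~\cite{HK} to create polynomial gaps, for edge-disjoint paths~\cite{GKRSY} and for longest directed paths and cycles~\cite{BHK}. Cutting a cube by a knapsack inequality is a device from~\cite{FT,BS}; we add polygon factors to the cube. In \S\,\ref{sec:diampm} we combine recursive substitution, as in~\cite{HK} and earlier in Karger, Motwani, and Ramkumar~\cite{KMR}, with ladders like the tower gadgets of~\cite{CS,NS,Wulf}.

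\emph{Circuit walks} relax edge walks by allowing certain steps through the interior. Black, N\"obel, and Steiner~\cite{BNS} proved $m^{1-\varepsilon}$-hardness for shortest monotone circuit walks in polygons, where edge distances are of course easy. On bipartite perfect matching polytopes, circuit walks from a vertex are the same as edge walks~\cite{CS,NS}. Theorems~\ref{thm:pm} and~\ref{thm:diampm} therefore also apply to the circuit distance and the circuit diameter.

\section{Hardness of distances}\label{sec:dist}

All our reductions, except the one in \S\,\ref{sec:diampm}, follow one pattern. They take an instance of length $\ell$ and a parameter $D$, and run in time $\poly(\ell,D)$. The size parameter of the output ($m$ or $N$) lies between $D$ and $D\cdot\poly(\ell)$. The quantity of interest is at most $\poly(\ell,\log D)$ in one case and $\Omega(D)$ in the other. Setting $D=\ell^C$ for a large constant $C=C(\varepsilon)$ then gives the stated bounds. We do not repeat this step, and we always assume that the instance is sufficiently large.

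\subsection{Perfect matching polytopes}\label{sec:pm}

The perfect matching polytope of a bipartite graph is described by nonnegativity and one equation per vertex of the graph. Two perfect matchings are adjacent on it exactly if their symmetric difference is a single cycle~\cite{Chv}. A step therefore \emph{flips} one alternating cycle.

\begin{theorem}\label{thm:pm}
Let $\varepsilon>0$. Given a bipartite graph with $N$ vertices and maximum degree three, and perfect matchings $M,M'$, it is NP-hard to distinguish whether their distance is at most $2$ or at least $N^{1-\varepsilon}$. This holds even if $M'$ is the unique optimum of a given objective and, in the first case, there is a monotone path of length $2$ from $M$ to $M'$.
\end{theorem}

We reduce from \emph{two disjoint paths} (2DP): given a digraph $H$ and distinct vertices $a,b,c,d$, are there vertex-disjoint paths from $a$ to $b$ and from $c$ to $d$? This problem is NP-complete~\cite{FHW}. We may delete all arcs that enter $a$ or $c$, or leave $b$ or $d$. We may also assume that in- and out-degrees are at most two, by routing the arcs at each vertex through a binary in-tree and a binary out-tree rooted at that vertex.

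The \emph{split graph} of $H$ has vertices $v^-,v^+$ and a \emph{split edge} $v^-v^+$ for each vertex $v$, and an edge $u^+v^-$ for each arc $(u,v)$. Directed paths from $u$ to $v$ in $H$ correspond to paths from $u^-$ to $v^+$ that alternate between split edges and other edges, starting with a split edge.

\paragraph{Reduction.}
Take copies $B_1,\dots,B_D$ of the split graph, and $4$-cycles $S_i=p_iq_ir_is_i$ for $0\le i\le D$, called \emph{squares}. We picture them in the order $S_0,B_1,S_1,\dots,B_D,S_D$. Add the edges
\[
q_{i-1}a_i^-,\ \ b_i^+p_i\quad(1\le i\le D),\qquad
d_{i+1}^+c_i^-\quad(1\le i<D),\qquad
d_1^+p_0,\qquad q_Dc_D^-.
\]
The resulting graph is bipartite, with $p_i,r_i$ on the minus side, and has maximum degree three. Each $B_i$ separates the pieces on its left from those on its right. It is joined to the left by one edge at each of $a_i^-,d_i^+$, and to the right by one edge at each of $b_i^+,c_i^-$.

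Let $M$ consist of all split edges and all edges $p_iq_i$ and $r_is_i$. Let $M'$ be obtained from $M$ by flipping every square. Give weight $0$ to the edges of $M'$, weight $N$ to the edges $p_iq_i$ and $r_is_i$, and weight $1$ to all others. Then $M'$ is the unique perfect matching of minimum weight.

\begin{lemma}
In a YES-instance there is a monotone path of length $2$ from $M$ to $M'$.
\end{lemma}
\begin{proof}
Go from left to right through all edges $p_iq_i$, using the path from $a$ to $b$ in each copy, and return using the path from $c$ to $d$. This gives an $M$-alternating cycle $C$. Let $M_1=M\triangle C$. Then $M_1\triangle M'$ is the single cycle obtained from $C$ by replacing each edge $p_iq_i$ with the path $p_is_ir_iq_i$. The weight of $M$ is $2N(D+1)$, that of $M_1$ lies between $N(D+1)$ and $N(D+1)+N/2$, and that of $M'$ is $0$.
\end{proof}

\begin{lemma}
In a NO-instance the distance from $M$ to $M'$ is at least $(D+1)/5$.
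\end{lemma}
\begin{proof}
Consider $t$ flips leading from $M$ to $M'$. Call a copy $B_i$ \emph{untouched} as long as no flipped cycle has met it. The current matching contains all split edges of an untouched copy.

We claim that no alternating cycle has vertices on both sides of an untouched copy $B_i$. Such a cycle would cross $B_i$ by two disjoint paths from $\{a_i^-,d_i^+\}$ to $\{b_i^+,c_i^-\}$. The four edges leaving $B_i$ are unmatched, so both paths begin and end with split edges, and each has ends of opposite signs. They therefore join $a_i^-$ to $b_i^+$ and $c_i^-$ to $d_i^+$, and solve the 2DP instance, a contradiction.

Hence each flip meets at most two untouched copies, and at most $2t$ copies are ever touched. At most $4t$ squares are next to these copies. Any other square can only be changed by flipping that square alone, so there are at most $t$ others. Thus $D+1\le5t$.
\end{proof}

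The two lemmas prove Theorem~\ref{thm:pm}.

\subsection{Simple polytopes}\label{sec:simple}

The previous construction relies on degeneracy: one step changes many tight inequalities. On a simple polytope a step exchanges only one. We instead let a step bypass many facets by cutting across a polygon, and the gate decides whether this cut exists.

\begin{theorem}\label{thm:simple}
Let $\varepsilon>0$. Given a simple polytope described by $m$ inequalities, a vertex $v$, and a linear objective with a unique optimum, it is NP-hard to distinguish whether some monotone path from $v$ to the optimum has length at most $m^\varepsilon$, or every path from $v$ to the optimum has length at least $m^{1-\varepsilon}$.
\end{theorem}

The following lemma is used here and in \S\,\ref{sec:diamsimple}.

\begin{lemma}\label{lem:cut}
Let $P$ be a product of convex polygons and a cube $[0,1]^n$. Let $f$ be a linear function that is integral on the vertices of $P$, let $L$ be an integer, and suppose that $Q=P\cap\{f\le L+\frac12\}$ is nonempty. Then $Q$ is simple, and each vertex of $Q$ is a vertex of $P$ or adjacent to one. Every edge of $Q$ is of one of two kinds:
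\begin{itemize}
\item a \emph{short edge}, along which each polygon coordinate stays within one edge of its polygon;
\item a \emph{chord}, along which $f=L+\frac12$ and the cube coordinates are fixed at a point of $\{0,1\}^n$.
\end{itemize}
\end{lemma}
\begin{proof}
The polytope $P$ is simple, and the hyperplane $f=L+\frac12$ avoids its vertices. A new vertex thus lies in the interior of an edge of $P$. It is on exactly $\dim P$ facets of $Q$, and is adjacent to the end of that edge with smaller $f$. An edge of $Q$ is part of an edge of $P$, or is the intersection of the hyperplane with a $2$-face of $P$. This face of $P$ is either a product of vertices and edges of the polygons and of the segments $[0,1]$, or a whole polygon times a vertex of the other factors. The two cases give the two kinds of edges.
\end{proof}

Our polygons are specified by an integer $T$ and disjoint sets of \emph{left heights} and \emph{right heights} in $\{1,\dots,T-1\}$. In coordinates $(h,y)$, where $h$ is the \emph{height}, the vertices are the \emph{bottom tip} $(0,0)$, the \emph{top tip} $(T,0)$, the points $(h,-h(T-h))$ for left heights $h$, and the points $(h,h(T-h))$ for right heights $h$. These points are in strictly convex position. The boundary consists of a left and a right chain between the tips, and $|\Delta y|\le T|\Delta h|$ along each edge.

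\paragraph{Reduction.}
We start from the NP-complete \emph{subset sum} problem: given positive integers $b_1,\dots,b_n,c$, does some subset of the $b_j$ sum to $c$? Let $b_0=1+b_1+\dots+b_n$. Let $\Pi$ be the polygon with $T=2D+1$, left heights $1,\dots,D$, and right heights $D+1,\dots,2D$. With $W=T+1$, define
\[
Q=\Bigl\{(h,y,x_0,\dots,x_n)\in\Pi\times[0,1]^{n+1}\;:\;
h+W\sum_{j=0}^nb_jx_j\le W(b_0+c)+D+\tfrac12\Bigr\}.
\]
The vertex $v$ is the bottom tip with $x=(1,0,\dots,0)$. We maximize
\[
h-y/(2T)-x_0+x_1+\dots+x_n.
\]
Climbing either chain improves the objective. The unique optimum is the top tip with $x=(0,1,\dots,1)$, which lies in $Q$ by the choice of $b_0$.

\paragraph{YES-instances.}
Raise the coordinates $x_j$ of a solution to $1$, one at a time. Climb the first edge of the right chain until the inequality becomes tight, at height $D+\frac12$. Take the chord to the left chain; this keeps $h$ and decreases $y$. We are now on the last edge of the left chain. Climb it to the top tip, while decreasing $x_0$ so that the inequality stays tight. This is one edge of $Q$, since $x_0$ drops by only $(D+\frac12)/(Wb_0)<1$. Finally, lower $x_0$ to $0$ and raise the remaining coordinates. The path is monotone and has $n+4$ steps.

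\paragraph{NO-instances.}
We have $|h-D-\frac12|<W$ on $\Pi$, so a chord would require $\sum_{j=0}^n b_jx_j=b_0+c$ with $x$ integral. This forces $x_0=1$ and yields a solution. Hence all edges are short. Both chains have $D+1$ edges, so every path from $v$ to the optimum has at least $D+1$ steps. This proves Theorem~\ref{thm:simple}.

\section{Hardness of diameters}

A gap in one distance does not give a gap in the diameter, since other pairs of vertices may be far apart in both cases. We now need shortcuts that are available from \emph{every} vertex.

\subsection{Simple polytopes}\label{sec:diamsimple}

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$. Given a simple polytope described by $m$ inequalities, it is $\Pi_2^P$-hard to distinguish whether its diameter is at most $m^\varepsilon$ or at least $m^{1-\varepsilon}$.
\end{theorem}

In particular, even an NP oracle does not give a polynomial-time $m^{1-\varepsilon}$-approximation, unless the polynomial hierarchy collapses.

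We reduce from \emph{generalized subset sum}: given $a\in\mathbb Z^k$, $b\in\mathbb Z^n$, and $c\in\mathbb Z$ in binary, is there for every $z\in\{0,1\}^k$ an $x\in\{0,1\}^n$ with $a\cdot z+b\cdot x=c$? This problem is $\Pi_2^P$-complete~\cite{BKLPR}. By complementing variables and dropping zero entries, we may assume that all entries of $a$ and $b$ are positive. We may assume $k\ge1$, by appending one large number to both $a$ and $b$ and adding it to $c$. We may also assume $\sum_ia_i\le c$, as otherwise the answer is trivially NO.

\paragraph{Reduction.}
Let $t$ be the smallest integer such that $K=2^t-1\ge k(2D+1)$. Set $W=2K+2$ and $A_i=Wa_i$. For $1\le i\le k$, let $\Pi_i$ be the polygon with $T=A_i+2D+1$ and the following four \emph{groups} of heights:
\[
\underbrace{1,\dots,D}_{\text{left}},\qquad
\underbrace{D+1,\dots,2D}_{\text{right}},\qquad
\underbrace{A_i+1,\dots,A_i+D}_{\text{left}},\qquad
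\underbrace{A_i+D+1,\dots,A_i+2D}_{\text{right}}.
\]
Write points of $P=\Pi_1\times\dots\times\Pi_k\times[0,1]^n\times[0,1]^t$ as $(u,x,w)$, and let $h_i$ be the height of $u_i\in\Pi_i$. Define
\[
f=\sum_{i=1}^kh_i+W\,b\cdot x+\sum_{j=1}^{t}2^{j-1}w_j,\qquad
L=Wc+K,\qquad Q=P\cap\{f\le L+\tfrac12\}.
\]
We say that $u$ \emph{encodes} $z\in\{0,1\}^k$ if $0\le h_i-z_iA_i\le2D+1$ for all $i$. In that case
\begin{equation}\label{eq:offset}
\sum_ih_i=W\,a\cdot z+o\qquad\text{for some } 0\le o\le K.
\end{equation}
Every tuple $u$ of polygon vertices encodes some $z$. By~\eqref{eq:offset} and $\sum_ia_i\le c$, the point $(u,0,0)$ is then a vertex of $Q$, which we call a \emph{base vertex}. By Lemma~\ref{lem:cut}, $Q$ is simple.

\begin{lemma}\label{lem:small}
In a YES-instance, $Q$ has diameter $O(k(n+t))$.
\end{lemma}
\begin{proof}
From any vertex of $Q$ we reach a vertex of $P$ in at most one step. We then reach a base vertex in at most $n+t$ steps by lowering the cube coordinates.

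Let $(u,0,0)$ be a base vertex where $u_i$ belongs to one of the four groups. Let $z$ and $o$ be as in~\eqref{eq:offset}. Choose $x\in\{0,1\}^n$ with $a\cdot z+b\cdot x=c$, and let $w$ be the binary representation of $K-o$. Then $f(u,x,w)=L$, so we can walk to $(u,x,w)$ in $Q$ by raising coordinates one at a time.

Fixing everything except $u_i$ gives a face of $Q$, namely $\Pi_i$ cut off at height $h_i+\frac12$. Within this face, go up from $u_i$ to the cut, follow the chord, and go down to the first vertex of the opposite chain. As the groups alternate between the chains, this vertex lies in the preceding group, or is the bottom tip if $u_i$ was in the first group. Now lower $x$ and $w$ to $0$. The whole move takes at most $2(n+t)+3$ steps and changes only $u_i$.

The top tip is adjacent to a vertex in the fourth group. So one step and four moves suffice to bring $u_i$ to the bottom tip. Doing this for each $i$, we reach one fixed vertex of $Q$ within $O(k(n+t))$ steps.
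\end{proof}

\begin{lemma}\label{lem:large}
In a NO-instance, $Q$ has diameter greater than $D$.
\end{lemma}
\begin{proof}
Fix $z$ for which no suitable $x$ exists. A point $(u,x,w)$ where $u$ encodes $z$ lies on no chord. Indeed, $f=L+\frac12$ and~\eqref{eq:offset} would give
\[
W\,|a\cdot z+b\cdot x-c|\le K+\tfrac12<W,
\]
which is impossible for $x\in\{0,1\}^n$.

Start from the base vertex where $u_i$ is the bottom tip if $z_i=0$ and the top tip if $z_i=1$. As long as each $u_i$ is on the boundary of $\Pi_i$ and within $D$ edges of its starting tip, $u$ encodes $z$, and the next step must use a short edge. By induction, after $j\le D$ steps each $u_i$ is on the boundary and within $j$ edges of its tip. Hence no base vertex that encodes a different vector is reached in $D$ steps.
\end{proof}

The description of $Q$ has $m=k(4D+2)+2(n+t)+1$ inequalities, whose coefficients have polynomial bit length. Since $t=O(\log(kD))$, Lemmas~\ref{lem:small} and~\ref{lem:large} prove Theorem~\ref{thm:main}.

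\subsection{Flow polytopes}\label{sec:flow}

The last reduction needs large numbers. We next obtain the same gap with a totally unimodular matrix and right-hand sides of absolute value at most $2$. For a digraph $G$ with vertices $s,t$, let $F(G)$ be the polytope of $s$--$t$ flows of value $1$ with $0\le x_e\le2$ on every arc $e$.

\begin{theorem}\label{thm:flow}
Let $\varepsilon>0$. Given a digraph $G$ with $m$ arcs, it is NP-hard to distinguish whether the diameter of $F(G)$ is at least $m^{1-\varepsilon}$ or at most $m^\varepsilon$.
\end{theorem}

Here a solution to the hard instance will close the gate rather than open it. We use the following standard consequence of the reduction of Papadimitriou and Yannakakis~\cite{PY} and the PCP theorem~\cite{ALMSS}; see also~\cite{KMR}. A single vertex counts as a path.

\begin{lemma}[\cite{PY,ALMSS}]\label{lem:ham}
There is a constant $0<\gamma<1$ for which it is NP-hard to distinguish whether an undirected graph $H$ on $n$ vertices has a Hamiltonian cycle (YES), or its vertices cannot be partitioned into fewer than $\gamma n$ paths (NO).
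\end{lemma}

We first describe the graph of $F(G)$. For $x,y\in F(G)$, call an arc $e$ \emph{free} unless $x_e=y_e\in\{0,2\}$. The midpoint of $x$ and $y$ can be perturbed in both directions exactly along the circulations supported on free arcs. So the dimension of the smallest face containing $x$ and $y$ is the cycle rank of the free arcs, viewed as an undirected multigraph. In particular, two vertices are adjacent exactly if their free arcs contain a single cycle.

A vertex $x$ is integral, and its arcs of value $1$ form a forest. Only $s$ and $t$ have odd degree in this forest, so it is an undirected $s$--$t$ path $R$. Subtracting one unit of flow along $R$ leaves a circulation with values in $\{0,2\}$; let $J$ be its support. Let $G_J$ be $G$ with the arcs of $J$ reversed. Then $R$ is a directed path of $G_J$. Conversely, every arc set $J$ with equal in- and out-degrees, together with a directed $s$--$t$ path $R$ of $G_J$, defines a vertex $(R,J)$. We use two kinds of adjacency:
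\begin{enumerate}
\item[(A)] $(R,J)$ and $(R',J)$, where $R$ and $R'$ are internally disjoint;
\item[(B)] $(R,J)$ and $(R,J\triangle C)$, where $C$ is a directed cycle of $G_J$ disjoint from $R$.
\end{enumerate}
Replacing $J$ with $J\triangle C$, for any directed cycle $C$ of $G_J$, is called a \emph{reversal}.

\paragraph{Reduction.}
The digraph $G$ has layers $V_0,\dots,V_{D+1}$, where $V_0=\{s,z_0\}$ and $V_{D+1}=\{t,z_{D+1}\}$. For $1\le i\le D$, the layer $V_i$ consists of a copy $H_i$ of $H$, with each edge replaced by two opposite arcs, and a vertex $z_i$ that receives an arc from every vertex of $H_i$. For $0\le i\le D$, we add all \emph{forward arcs} from $V_i$ to $V_{i+1}$, and one \emph{back arc} $(z_{i+1},z_i)$.

\begin{lemma}\label{lem:flowlarge}
In a YES-instance, $F(G)$ has diameter at least $D/2$.
\end{lemma}
\begin{proof}
Let $x^0=(R^0,\emptyset)$, where $R^0$ visits each of $V_1,\dots,V_D$ in turn, following a Hamiltonian path of $H_i$ and then going to $z_i$. Call such a layer \emph{intact} in a vertex $x=(R,J)$ if $x$ agrees with $x^0$ on all arcs with an end in that layer. An intact layer is the vertex set of a subpath of $R$.

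Let $y$ be adjacent to $x$, and let $C$ be the unique cycle of free arcs, which is the support of $x-y$. The cycle rank of $R\cup C$ is one, so $R\cap C$ is empty or a path. For an intact layer $V_i$, the vertices of $C$ in $V_i$ are therefore consecutive on $C$. Hence $C-V_i$ is connected, and lies on one side of $V_i$. It follows that $C$ meets at most two intact layers, and all others remain intact in $y$.

There are $D$ intact layers in $x^0$, and none in a vertex whose path uses one vertex per layer. The bound follows.
\end{proof}

For the other case, note that between two consecutive layers, $J$ contains either no arc, or the back arc and exactly one forward arc. In both cases $G_J$ has exactly one arc from $V_{i+1}$ to $V_i$. No arc of $J$ is incident with $s$ or $t$.

A \emph{transversal} for $J$ is a path $s,w_1,\dots,w_D,t$ in which each $w_i$ lies in $H_i$ and is not an end of a forward arc of $J$. This excludes at most two vertices per layer, and a transversal is a directed path of $G_J$.

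\begin{lemma}\label{lem:avoid}
In a NO-instance, let $X$ be a directed cycle of $G_J$, or a directed path of $G_J$ with both ends in $V_0\cup V_{D+1}$. Then some transversal for $J$ has no inner vertex on $X$.
\end{lemma}
\begin{proof}
Between two consecutive layers, $X$ moves backward at most once, and hence forward at most twice. So it enters $V_i$ at most three times. After deleting $z_i$, its vertices in $H_i$ are partitioned into at most four paths of $H$. Thus $X$ misses at least $\gamma n-4\ge3$ vertices of $H_i$, and one of these can serve as $w_i$.
\end{proof}

\begin{lemma}\label{lem:flowsmall}
In a NO-instance, $F(G)$ has diameter $O(n^2)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:avoid} and (A), one step changes the path of any vertex into a transversal. Any two transversals are internally disjoint from a third. So any two vertices with the same $J$ are within distance $4$. By Lemma~\ref{lem:avoid} and (B), any reversal can then be carried out in at most $5$ steps. It remains to turn an arbitrary $J$ into $\emptyset$ with $O(n^2)$ reversals.

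We first remove the arcs between layers. For $0\le i\le D$, let $(v_i,u_{i+1})$ be the forward arc of $J$ from $V_i$ to $V_{i+1}$. If there is none, set $v_i=z_i$ and $u_{i+1}=z_{i+1}$. In both cases, the arc of $G_J$ from $V_{i+1}$ to $V_i$ leads from $u_{i+1}$ to $v_i$. Also $v_0=z_0$ and $u_{D+1}=z_{D+1}$. For $1\le i\le D$, flow conservation shows that $J$ contains a path from $u_i$ to $v_i$ inside $V_i$, possibly of length zero. Traversing these paths backward, we obtain a directed path $X$ of $G_J$ from $z_{D+1}$ to $z_0$.

Take a transversal that avoids $X$, close $X$ to a cycle with the path $Y=z_0,w_1,\dots,w_D,z_{D+1}$, and reverse this cycle. The arcs of $J$ between layers are now exactly those of $Y$ and all back arcs. They form one directed cycle, which a second reversal removes.

Now $J$ decomposes into directed cycles inside the layers, at most $n^2$ per layer. These avoid $z_i$, which has no outgoing arc within $V_i$. In each layer that has such a cycle, pick one, say $C_i$, and redefine $(v_i,u_i)$ to be one of its arcs. In every other layer, let $u_i=v_i$ be any vertex of $H_i$. Reverse the cycle
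\[
z_0,\ u_1,v_1,\ u_2,v_2,\ \dots,\ u_D,v_D,\ z_{D+1},z_D,\dots,z_0
\]
of $G_J$, which uses the chosen arcs backward (where $u_i=v_i$, the vertex is visited once). The arcs added to $J$, together with the remaining parts of the $C_i$, form one directed cycle. A second reversal removes it. So two reversals delete one cycle from every layer that has one, and $2n^2$ reversals delete them all.
\end{proof}

Since $m=\Theta(Dn^2)$, Lemmas~\ref{lem:flowlarge} and~\ref{lem:flowsmall} prove Theorem~\ref{thm:flow}.

\subsection{Perfect matching polytopes}\label{sec:diampm}

The chain of \S\,\ref{sec:pm} does not settle the diameter, because some other perfect matching may close all gates even in a YES-instance. We use recursion instead, and obtain a smaller gap.

\begin{theorem}\label{thm:diampm}
The diameter of the perfect matching polytope of a bipartite graph on $N$ vertices is NP-hard to approximate within any constant factor. For every $\varepsilon>0$, it has no polynomial-time $2^{\log^{1-\varepsilon}N}$-approximation, unless NP has quasi-polynomial-time algorithms.
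\end{theorem}

Let $H$ be as in Lemma~\ref{lem:ham}. Replace each edge by two opposite arcs and let $B$ be the split graph. Call one split edge the \emph{root}, and the other $r=n-1$ split edges \emph{marked}. Set $\beta=1-\gamma/4$.

\begin{lemma}\label{lem:base}
In a YES-instance, $B$ has a Hamiltonian cycle through all split edges. In a NO-instance, every cycle of $B$ has at most $\beta r$ marked edges.
\end{lemma}
\begin{proof}
The first claim is immediate. For the second, suppose that a cycle misses $j$ split edges, and delete from it the ends of these edges. At most $\max\{1,2j\}$ pieces remain. Each alternates between split edges and other edges, so it traces a path of $H$. Adding $j$ single vertices partitions $H$ into at most $3j+1$ paths. Hence $j\ge(\gamma n-1)/3$, and $n-j\le\beta r$ for large $n$.
\end{proof}

\paragraph{Reduction.}
Let $G$ and $G'$ be bipartite graphs, each with sides of equal size. Let $e=u^+v^-$ be an edge of $G$, and let $G'$ have a root edge $e'=p^+q^-$. To \emph{substitute} $G'$ for $e$, delete $e$ and $e'$ and add $u^+q^-$ and $p^+v^-$.

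A perfect matching of the result uses both new edges or neither. It thus corresponds to perfect matchings of $G$ and $G'$ that use both of $e,e'$ or neither. Likewise, a cycle through the new edges corresponds to a cycle of $G$ through $e$ and a cycle of $G'$ through $e'$. It is alternating exactly if both of these are.

Let $G_1=B$. Obtain $G_k$ from $B$ by substituting a copy of $G_{k-1}$ for each marked edge. The root of $G_k$ is that of $B$, and its $r^k$ marked edges are those of the copies. The split edges give a perfect matching $M^*$ of $G_k$ that contains the root and all marked edges. By Lemma~\ref{lem:base} and induction on $k$:
\begin{itemize}
\item in a YES-instance, $G_k$ has a Hamiltonian cycle $Z$ containing $M^*$;
\item in a NO-instance, every cycle of $G_k$ has at most $(\beta r)^k$ marked edges.
\end{itemize}

Let $D=|V(G_k)|$, an even number. A \emph{ladder} is a $2\times(D+1)$ grid with rungs $\rho_0,\dots,\rho_D$ and root $\rho_0$. The final graph $G$ is obtained from $G_k$ by substituting a ladder for each marked edge.

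Every cycle of a ladder contains exactly two rungs. A perfect matching of a ladder is determined by its rungs, and their number is odd. Call it \emph{clean} if its only rung is $\rho_0$; the outer cycle is then alternating. Otherwise, let $j\ge1$ be smallest with $\rho_j$ matched. The cycle through $\rho_0$ and $\rho_j$ is alternating, and flipping it removes $\rho_j$. In both cases there is an alternating cycle through the root, so every flip in $G_k$ extends to a flip in $G$.

\paragraph{YES-instances.}
Take any perfect matching of $G$. With at most $D/4$ flips, turn the corresponding matching of $G_k$ into $M^*$. Each ladder now has its root matched, and an even number, at most $D$, of other matched rungs. Flip $Z$ a total of $D$ times. In each ladder, use these flips first to remove the other rungs one by one, and then to flip the outer cycle an even number of times. We arrive at $M^*$ with all ladders clean. The diameter is thus at most $2(D/4+D)\le3D$.

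\paragraph{NO-instances.}
Extend $M^*$ to $G$ in two ways: with all ladders clean, and with all rungs matched. These matchings differ in $Dr^k$ rungs. A cycle of $G$ meets at most $(\beta r)^k$ ladders, and contains at most two rungs of each. The diameter is thus at least $D\beta^{-k}/2$.

The gap is $\beta^{-k}/6$, and $N=n^{O(k)}$. Constant $k$ gives the first claim of Theorem~\ref{thm:diampm}. For $k=\lceil\log^{2/\varepsilon}n\rceil$ we have $\log^{1-\varepsilon}N=o(k)$, which gives the second.

\section{Conclusions}

Distances, monotone distances, and diameters of polytopes admit no efficient $m^{1-\varepsilon}$-approximation unless P${}={}$NP. Neither simplicity nor total unimodularity alone makes these problems easier to approximate.

Two cases are not settled by our arguments. For the diameter of bipartite perfect matching polytopes, our lower bound is subpolynomial, while the trivial upper bound is linear. A chain as in \S\,\ref{sec:pm} might close this gap, given a gate for which it is hard to decide whether \emph{some} perfect matching closes it. Also, our simple polytopes have exponentially large coefficients, and our totally unimodular polytopes are degenerate. We do not know how well the diameter can be approximated when both restrictions hold at once.

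\paragraph{AI disclosure.} This paper was written by an AI system. The account of earlier work on polytopes is given from memory and may omit very recent preprints.

\small
\begin{thebibliography}{99}

\bibitem{Aich} O.~Aichholzer, J.~Cardinal, T.~Huynh, K.~Knauer, T.~M\"utze, R.~Steiner, and B.~Vogtenhuber. Flip distances between graph orientations. \emph{Algorithmica} 83, 2021.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.

\bibitem{BKLPR} P.~Berman, M.~Karpinski, L.~Larmore, W.~Plandowski, and W.~Rytter. On the complexity of pattern matching for highly compressed two-dimensional texts. \emph{J. Comput. Syst. Sci.} 65, 2002.

\bibitem{BHK} A.~Bj\"orklund, T.~Husfeldt, and S.~Khanna. Approximating longest directed paths and cycles. \emph{ICALP}, 2004.

\bibitem{BNS} A.~Black, C.~N\"obel, and R.~Steiner. Short circuit walks in fixed dimension. Preprint, 2025.

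\bibitem{BS} A.~Black and R.~Steiner. Finding short paths on simple polytopes. Preprint, 2026.

\bibitem{CS} J.~Cardinal and R.~Steiner. Inapproximability of shortest paths on perfect matching polytopes. \emph{IPCO}, 2023.

\bibitem{Chv} V.~Chv\'atal. On certain polytopes associated with graphs. \emph{J. Combin. Theory Ser. B} 18, 1975.

\bibitem{DKS} J.~De~Loera, S.~Kafer, and L.~Sanit\`a. Pivot rules for circuit-augmentation algorithms in linear optimization. \emph{SIAM J. Optim.} 32, 2022.

\bibitem{FHW} S.~Fortune, J.~Hopcroft, and J.~Wyllie. The directed subgraph homeomorphism problem. \emph{Theoret. Comput. Sci.} 10, 1980.

\bibitem{FT} A.~Frieze and S.-H.~Teng. On the complexity of computing the diameter of a polytope. \emph{Comput. Complexity} 4, 1994.

\bibitem{GKRSY} V.~Guruswami, S.~Khanna, R.~Rajaraman, B.~Shepherd, and M.~Yannakakis. Near-optimal hardness results and approximation algorithms for edge-disjoint paths and related problems. \emph{J. Comput. Syst. Sci.} 67, 2003.

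\bibitem{HK} J.~Hu and L.~Kozma. Non-adaptive Bellman-Ford: Yen's improvement is optimal. arXiv:2402.10343.

\bibitem{Ito} T.~Ito, N.~Kakimura, N.~Kamiyama, Y.~Kobayashi, and Y.~Okamoto. Shortest reconfiguration of perfect matchings via alternating cycles. \emph{SIAM J. Discrete Math.} 36, 2022.

\bibitem{KMR} D.~Karger, R.~Motwani, and G.~Ramkumar. On approximating the longest path in a graph. \emph{Algorithmica} 18, 1997.

\bibitem{KO} P.~Kleinschmidt and S.~Onn. On the diameter of convex polytopes. \emph{Discrete Math.} 102, 1992.

\bibitem{NS} C.~N\"obel and R.~Steiner. Complexity of polytope diameters via perfect matchings. \emph{SODA}, 2025.

\bibitem{PY} C.~Papadimitriou and M.~Yannakakis. The traveling salesman problem with distances one and two. \emph{Math. Oper. Res.} 18, 1993.

\bibitem{San} L.~Sanit\`a. The diameter of the fractional matching polytope and its hardness implications. \emph{FOCS}, 2018.

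\bibitem{Wulf} L.~Wulf. Computing the polytope diameter is even harder than NP-hard (already for perfect matchings). \emph{FOCS}, 2025.

\end{thebibliography}
\end{document}
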